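\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\A{\mathbb{A}}
\def\F{\mathcal{F}}
\def\X{\mathcal{X}}
\def\G{\mathcal{G}}
\def\fm{\mathfrak{m}}
\def\fq{\mathfrak{q}}
\def\Nm{\mathbf{N}}
\def\As{\operatorname{As}}
\def\diag{\operatorname{diag}}
\def\Re{\operatorname{Re}}
\def\hgt{\operatorname{ht}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Density-One Non-Vanishing of Central $L$-Values for $U(n)\times U(2n+1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an imaginary quadratic field. The refined Gross-Prasad conjecture for unitary groups, formulated by R.~N.~Harris and now a theorem, expresses a period integral through a central Rankin-Selberg $L$-value. It does not say how often that value is non-zero. We fix a form on $U(n)$, twist it by ring class characters of small prime conductor, and pair it with the forms of large prime level on $U(2n+1)$. Under a mild condition on the weights, we prove for every $n$ that $100\%$ of the central values with root number $+1$ are non-zero. The proof combines a large sieve inequality, obtained from the period for $U(2n)\subset U(2n+1)$, with Galois conjugation.
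\end{abstract}
\maketitle

\section{Non-Vanishing of Gross-Prasad Periods}\label{intro}

Following Ichino and Ikeda \cite{II}, Harris \cite{Har} conjectured that the square of the period
\begin{equation}\label{period}
\int_{[U(N)]}\varphi_{N+1}(h)\varphi_N(h)\,dh
\end{equation}
is an explicit multiple of $L(1/2,BC(\pi_{N+1})\times BC(\pi_N))$. This was proved in \cite{BPLZZ,BPCZ}, and extended to Bessel periods in \cite{BPC}. So the vanishing of a period has become a question about a central value. The expected answer is that, in a large family, almost every central value with root number $+1$ is non-zero.

The known results are much weaker. For $GL_2$, the mollifier method of Iwaniec and Sarnak \cite{IS} reaches one half of the even forms. In higher rank, first moments have been computed by Nelson and Venkatesh \cite{NV} and by Michel, Ramakrishnan and Yang \cite{MRY}. They produce many non-zero values, but not a positive proportion. Rohrlich \cite{Roh} and Chinta \cite{Chi} proved non-vanishing for almost all character twists of a $GL_2$ form, by averaging over Galois conjugates. The corresponding statement for anticyclotomic towers in higher rank is a conjecture of Liu \cite{Liu}; see also \cite{LTX}. We prove a density-one theorem in which both ranks are arbitrarily large.

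Let $E$ be an imaginary quadratic field and $\A$ the ad\`ele ring of $\Q$. Let $n\geq1$ and $m=2n+1$, and let $G$ be the quasi-split unitary group in $m$ variables for $E/\Q$. We fix the following data.
\begin{itemize}
\item A cuspidal representation $\tau$ of $GL_n(\A_E)$ which is conjugate-symplectic, i.e.\ $L(s,\tau,\As^-)$ has a pole at $s=1$. Its archimedean parameter is $\bigoplus_j(z/\bar z)^{l_j}$, with distinct $l_j\in\frac12+\Z$. Thus $\tau$ is a base change from $U(n)$, twisted by a character when $n$ is odd.
\item A finite set $S$ of primes, containing $2$, the primes at which $E$ or $\tau$ ramifies, and at least one split prime.
\item For each $p\in S$, a generic square-integrable representation $\pi_p^0$ of $G(\Q_p)$, which is supercuspidal if $p$ splits.
\item A generic discrete series representation $\pi^0_\infty$ of $G(\mathbb R)$. Its base change has parameter $\bigoplus_i(z/\bar z)^{k_i}$, with distinct $k_i\in\Z$.
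\end{itemize}
For a split prime $q\notin S$, let $\F(q)$ be the set of cuspidal representations $\pi$ of $G(\A)$ such that:
\begin{enumerate}
\item $\pi_v\cong\pi_v^0$ for $v\in S\cup\{\infty\}$, up to an unramified twist if $v$ splits;
\item $\pi_q$, as a representation of $GL_m(\Q_q)$, has conductor $q$ and ramified central character;
\item $\pi_p$ is spherical at every other prime.
\end{enumerate}
We write $\Pi=BC(\pi)$. We will see that $|\F(q)|\asymp q^m$. Let $\X(R)$ be the set of ring class characters of $E$ whose conductor is a split prime $r\in(R,2R]$.

\begin{theorem}\label{main}
Suppose that $|k_i+l_j|>1/2$ for all $i,j$. There is a $\delta_0>0$ with the following property. Let $0<\delta\leq\delta_0$ and $A\geq1$, and put $R=q^\delta$. Then
$$
\frac{\#\{(\pi,\chi)\in\F(q)\times\X(R):\ \epsilon(\tfrac12,\Pi\times\tau\chi)=1,\ L(\tfrac12,\Pi\times\tau\chi)=0\}}{|\F(q)|\cdot|\X(R)|}\ll\frac1{(\log q)^A}.
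$$
\end{theorem}

These $L$-functions have degree $2n(2n+1)$ over $\Q$. Their root number depends only on the signs $\chi(\mathfrak p)$ at the ramified primes of $E$ (Proposition \ref{afe}). Let $\epsilon_0$ be its value when all these signs are $+1$. This is the case for a positive proportion of $\X(R)$. By the Gan-Gross-Prasad conjecture for unitary groups \cite{GGP}, as proved in \cite{BPCZ,BPC}, the theorem has the following consequence.

\begin{corollary}
Suppose in addition that $\epsilon_0=1$, and consider only characters with root number $+1$. Let $q\to\infty$.
\begin{enumerate}
\item For $100\%$ of the triples $(\pi,\chi_1,\chi_2)$, the period \eqref{period} with $N=2n$ is non-zero on a pair of cuspidal representations with base changes $\Pi$ and $\tau\chi_1\boxplus\tau\chi_2$.
\item If $n$ is even, then for $100\%$ of the pairs $(\pi,\chi)$, the Bessel period for $U(n)\times U(2n+1)$ is non-zero on a pair of cuspidal representations with base changes $\tau\chi$ and $\Pi$.
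\end{enumerate}
In each case the unitary groups are the ones selected by the local conjecture.
\end{corollary}

\begin{remark}
We do not prove density one for the period \eqref{period} when both base changes are cuspidal, and we do not treat a single fixed $\chi$. The condition on the weights is used only in Theorem \ref{galois}. We rely on the endoscopic classification \cite{Mok}, whose remaining hypotheses are supplied by \cite{AGIKMS,HD}.
\end{remark}

Here is the idea. The Hecke field of $\Pi$ has degree $O(q^m)$, so it can overlap with only $O(\log q)$ independent cyclotomic fields. For most $\chi$, therefore, one vanishing central value forces vanishing on a large set $Y$ of conjugates of $\chi$, and $Y$ can be chosen independently of $\pi$. We then show that the average of $L(1/2,\Pi\times\tau\chi)$ over $Y$ is non-zero for almost all $\pi$. This requires a mean value estimate for Dirichlet polynomials of length slightly more than $q^n$. We write these polynomials as periods \eqref{period} against incomplete Eisenstein series on $U(n,n)$. At level $q$, the region where those series are not negligible embeds in $[G]$, so Bessel's inequality applies without loss.

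The use of Galois averages goes back to Rohrlich \cite{Roh}. The embedding argument is related to the stable averages of Michel and Ramakrishnan \cite{MR}. Proposition \ref{invert} is an instance of the unitarity of unfolding, which was emphasized by Sakellaridis and Venkatesh \cite{SV}. Lemma \ref{pin} is a Galois-theoretic version of a conditioning argument from \cite{RT}.

Section \ref{familysec} describes the family $\F(q)$. Section \ref{localsec} contains the local calculations, and Section \ref{sievesec} the two large sieve inequalities. Section \ref{galoissec} constructs the sets $Y$, and Section \ref{finalsec} proves Theorem \ref{main}. Some standard facts about $L$-functions are collected in the appendix.

Implied constants may depend on the fixed data, on $\delta$ and $A$, and on an arbitrarily small $\varepsilon>0$. The letter $C$ denotes a constant depending only on $n$. We always assume that $q$ is large.

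\section{The Family $\F(q)$}\label{familysec}

\subsection{The groups}
Give $E^m$ the ordered basis $e_1,\dots,e_n,e_0,e_{-n},\dots,e_{-1}$ and the hermitian form $\langle e_i,e_j\rangle=\delta_{i,-j}$. Then $G=U(E^m)$, and the stabilizer $H$ of $e_0$ is $U(n,n)$. Let $N\subset G$ be the group of upper triangular unipotent matrices, and put $N_H=N\cap H$.

Let $P=MU_P$ be the stabilizer in $H$ of the span of $e_1,\dots,e_n$. For $a\in GL_n(E)$, write $\hat a\in M$ for the element acting by $a$ on this span. Let $U$ be the unipotent radical of the stabilizer of the same span in $G$. Then $U_P\backslash U\cong E^n$. We choose representatives $u(x)$ with $u(x)e_0=e_0+x$, whose entries are polynomials of degree at most $2$ in $x$ and $\bar x$. Absolute values are the normalized ones of $E$, unless we say otherwise.

Let $\psi$ be the standard character of $\A/\Q$. We also write $\psi$ for the generic character $u\mapsto\psi(\operatorname{tr}(u_{1,2}+\dots+u_{n,n+1}))$ of $N(\A)$. For $p\notin S$, put $K_p=G(\Z_p)$. Haar measures are fixed once and for all, with the integral points of each group having volume $1$ outside $S$.

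Write $q=\fq\bar\fq$, and use $\fq$ to identify $G(\Q_q)$ with $GL_m(\Q_q)$. Let $K_1\subset K_q$ consist of the matrices whose last row is $(0,\dots,0,1)$ modulo $q$. Put
$$
\kappa=\begin{pmatrix}0&I_{n+1}\\ I_n&0\end{pmatrix},\qquad K_1'=\kappa K_1\kappa^{-1}.
$$
Then $K_1$ is the stabilizer of $e_1$ modulo $\bar\fq$, and $K_1'$ is the stabilizer of $e_0$ modulo $\bar\fq$. Both have volume $(q^m-1)^{-1}$, and $K_1'$ contains $H(\Z_q)$.

\subsection{The size of the family}

\begin{proposition}\label{size}
For $\pi\in\F(q)$, the representation $\Pi$ is cuspidal, regular algebraic and everywhere tempered. Moreover $|\F(q)|\asymp q^m$.
\end{proposition}

\begin{proof}
Consider any discrete automorphic representation which is supercuspidal at a split prime and has the infinitesimal character of $\pi_\infty^0$. By \cite{Mok}, it has multiplicity one and its base change is cuspidal. The base change is regular algebraic, hence tempered \cite{Clo,Car}. The representation itself is then tempered too.

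Take a test function $f=\otimes f_v$ as follows. At $\infty$ and at the non-split primes of $S$, let $f_v$ be a pseudo-coefficient of $\pi_v^0$. At the split primes of $S$, use the idempotent of a type for $\pi_v^0$, scaled to have trace $1$. At $q$, use $e_{K_1}-e_{K_0}$, where $K_0=\Z_q^\times K_1$ and $e_K$ is the idempotent attached to $K$. Elsewhere use $1_{K_p}$. The simple trace formula \cite[Theorem 7.1]{Art} applies, and its spectral side is $|\F(q)|$.

The geometric side is a sum over a finite set of elliptic classes $\gamma$. This set does not depend on $q$, because $f_q$ is supported in $K_q$. For large $q$, the orbital integral at $q$ is $\int_{K_q}f_q(k^{-1}\gamma k)\,dk$ by \cite[\S7]{Kot}. This is the number of non-zero row vectors over $\mathbb F_q$ fixed by $\gamma$, minus the number of fixed lines. It is $q^m+O(q^{m-1})$ for $\gamma=1$, and $O(q^{m-1})$ otherwise. Since $f_v(1)>0$ for all $v$, the result follows.
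\end{proof}

\subsection{Whittaker coefficients}
For each $v$ we choose a Whittaker function $W_v$ of $\pi_v$ with $W_v(1)=1$. For $v\in S\cup\{\infty\}$ it is a fixed function in the model of $\pi_v^0$, multiplied by the twisting character when $v$ splits. At $q$ it is the $K_1$-fixed newvector, and elsewhere it is spherical. Let $\varphi_\pi\in\pi$ be a form of $L^2$-norm $1$ on the corresponding line. Its Whittaker function is $c(\pi)\prod_vW_v$ for a constant $c(\pi)$.

\begin{proposition}\label{weight}
There is a constant $C_0$ such that $|c(\pi)|^{-2}\ll(\log q)^{C_0}$.
\end{proposition}

\begin{proof}
Each $\pi_v$ is the generic member of its packet. By descent \cite{GRS} and multiplicity one, $\pi$ is globally generic. We apply the formula conjectured in \cite{LM} and proved for unitary groups in \cite{BPC,Mor}. Up to a fixed constant, it expresses $|c(\pi)|^2$ as $L(1,\Pi,\As^-)^{-1}$ times a product of normalized local factors. These factors are $1$ at the spherical places, and are fixed non-zero numbers at $S\cup\{\infty\}$.

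At $q$, the factor is $|W_q(1)|^2/\|W_q\|^2$ for the Kirillov norm, up to Euler factors which are bounded above and below. The formula for the newvector in \cite{Miy} and temperedness give $\|W_q\|\asymp1$. Now apply Proposition \ref{asai}.
\end{proof}

We will use the rapid decay of cusp forms in the following form. Let $\varphi$ be a cusp form on $G$ or on $GL_n/E$ of principal level $D$. Then for every $B\geq0$,
\begin{equation}\label{decay}
|\varphi(g)|\ll_B D^{C_B}\,\mathcal S_B(\varphi)\,\hgt(g)^{-B}.
\end{equation}
Here $\hgt$ is a height on the automorphic quotient modulo the center, and $\mathcal S_B$ is an archimedean $L^2$-Sobolev norm. This is the usual estimate \cite[I.2.10]{MW}. Its proof gives the polynomial dependence on $D$, since $D$ enters only through the volume of the level subgroup and the denominators in the Fourier expansions. In particular, $\sup|\varphi_\pi|\ll q^C$.

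\section{Local Integrals of Whittaker Functions}\label{localsec}

In this section we work at one place $v$ of $\Q$, and write $G$ for $G(\Q_v)$, and so on. Let $\tau$ be a tempered representation of $GL_n(E_v)$, realized in its $\psi^{-1}$-Whittaker model. Let $N_n\subset P_n$ be the upper unipotent and mirabolic subgroups of $GL_n(E_v)$. We use the norm $\int_{N_n\backslash P_n}|W|^2$ on $\tau$, which is invariant by theorems of Bernstein and Baruch.

By a \emph{section} of parameter $s$ we mean a smooth function $\Psi:G\to\tau$ such that
$$
\Psi(u\hat ag)=|\det a|^{s+(n-1)/2}\tau(a)\Psi(g)\qquad(u\in U_P,\ a\in GL_n(E_v)).
$$
For each $g$, the function $h\mapsto\Psi(hg)$ lies in $\operatorname{Ind}_P^H\tau|\det|^{s-1/2}$. For a Whittaker function $W$ on $G$, put
$$
Z(W,\Psi)=\int_{N_H\backslash G}W(g)\,\Psi(g)(1)\,dg.
$$
For the sections below, this converges absolutely when $\Re s$ is large, by the usual gauge estimates. When $\Re s=1/2$, put $\|\Psi\|^2=\int_{P\backslash G}\|\Psi(g)\|^2dg$.

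\subsection{The unramified case}
Let $v=p\notin S$, and suppose that $\tau$ is unramified, with normalized spherical vector $W_\tau$. Let $K\subset K_p$ be an open subgroup containing $H(\Z_p)$. Let $\Psi^K_s$ be the section supported on $PK=HK$ which equals $\operatorname{vol}(K)^{-1}W_\tau$ on $K$. For $K$-fixed $W$ we have
\begin{equation}\label{basic}
Z(W,\Psi^K_s)=\int_{N_n\backslash GL_n}W(\hat a)W_\tau(a)|\det a|^{s-(n+1)/2}da,\qquad\|\Psi_s^K\|^2=\frac{\|W_\tau\|^2}{\operatorname{vol}(K)}.
\end{equation}

\begin{theorem}[\cite{GPS,BAS,GRS}]\label{unram}
If $W$ is the normalized spherical Whittaker function of $\pi$, then
$$
Z(W,\Psi_s^{K_p})=\frac{L(s,\Pi\times\tau)}{L(2s,\tau,\As^+)}.
$$
\end{theorem}

By the Iwasawa decomposition, the left side is also
\begin{equation}\label{series}
\sum_tA_\pi(t)A_\tau(t)|\det t|^s.
\end{equation}
Here $t$ runs over the dominant integral diagonal matrices in $GL_n(E_p)$, modulo units. The numbers $A_\pi(t)$ and $A_\tau(t)$ are $W(\hat t)$ and $W_\tau(t)$, divided by the square roots of the modulus characters of the respective Borel subgroups. By the Casselman-Shalika formula, they grow at most polynomially in the valuation of $\det t$ when $\pi$ is tempered.

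\subsection{The integral at $q$}

\begin{proposition}\label{atq}
Let $v=q$. Let $\pi$ be tempered of conductor $q$ with newvector $W$, where $W(1)=1$, and let $\tau$ be unramified. Then
$$
Z(\pi(\kappa)W,\Psi_s^{K_1'})=z_\pi z'_\tau\,q^{n(s-1/2)}\frac{L(s,\Pi\times\tau)}{L(2s,\tau,\As^+)}.
$$
Here $z_\pi$ depends only on $\pi$, $z'_\tau$ depends only on $\tau$, and both have absolute value $1$.
\end{proposition}

\begin{proof}
In this proof $|\cdot|$ is the absolute value of the determinant on $GL_n(\Q_q)$. After conjugating by a diagonal matrix of signs, we may assume that the Whittaker character is the standard one of $GL_m$. Put $\tau_1=\tau_\fq$ and $\tau_2=\tau_{\bar\fq}^\vee$, with spherical vectors $W_1$ and $W_2$. For $a\in GL_n(\Q_q)$, set
\begin{align*}
I_a&=\int_{N_n\backslash GL_n}W(\diag(a,1,b)\kappa)\,W_2(b)\,|b|^{s_2+(n-1)/2}\,db,\\
J_a&=\int_{N_n\backslash GL_n}\int_{\operatorname{Mat}_n}W\begin{pmatrix}b&0&0\\x&a&0\\0&0&1\end{pmatrix}W_2(b)\,|b|^{s_2-(n+1)/2}\,dx\,db.
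\end{align*}
By \eqref{basic}, we want the value of $\int I_aW_1(a)|a|^{s_1-(n+1)/2}da$ at $s_1=s$ and $s_2=1-s$. Apply the local functional equation for $GL_m\times GL_n$ \cite[Theorem 2.7]{JPSS} to the translate of $W$ by $\diag(I_n,a,1)$. It gives
\begin{equation}\label{fe}
I_a=\gamma(s_2,\pi\times\tau_2,\psi)\,J_a.
\end{equation}

We claim that
\begin{equation}\label{claim}
\int_{N_n\backslash GL_n}J_aW_1(a)|a|^{s_1-(n+1)/2}da=\frac{L(s_1,\pi\times\tau_1)L(s_2,\pi\times\tau_2)}{L(1+s_1-s_2,\tau_1\times\tau_2^\vee)}.
\end{equation}
Both sides are regarded as power series in $q^{-s_1}$ whose coefficients are Laurent series in $q^{-s_2}$.

First let $\pi$ be unramified, with Satake parameters $\alpha_1,\dots,\alpha_m$, and let $W$ be spherical. Then \eqref{claim} follows from \eqref{fe} and Theorem \ref{unram}, applied to unramified twists of $\tau_1$ and $\tau_2$. Also, \eqref{fe} shows that $J_a=0$ unless $a$ is dominant and integral modulo $N_n$ and $GL_n(\Z_q)$. For each $a$, the integrand of $J_a$ is compactly supported in $x$, uniformly in $b$ and the $\alpha_i$ \cite[(2.6)]{JPSS}. So each coefficient on the left of \eqref{claim} is a fixed finite combination of values $W(\diag(h,1))$. These values are polynomials in the $\alpha_i$, and hence \eqref{claim} is a collection of polynomial identities.

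Now let $\pi$ have conductor $q$. By \cite{Miy}, the values $W(\diag(h,1))$ are given by the same polynomials. One takes the $\alpha_i$ to be the parameters of $L(s,\pi)$, padded with zeros. Since the $\tau_i$ are unramified, the right side of \eqref{claim} specializes in the same way. This proves the claim.

Multiplying \eqref{claim} by the $\gamma$-factor and specializing, we obtain
$$
\epsilon(1-s,\pi\times\tau_2,\psi)\,\frac{L(s,\pi\times\tau_1)L(s,\pi^\vee\times\tau_2^\vee)}{L(2s,\tau_1\times\tau_2^\vee)}.
$$
Finally, $\epsilon(1-s,\pi\times\tau_2,\psi)=\epsilon(1/2,\pi,\psi)^n\,\omega_{\tau_2}(q)\,q^{n(s-1/2)}$.
\end{proof}

\subsection{Inverting the local integral}
At the remaining places we need sections for which $Z$ is constant in $s$. At the conductor of $\chi$ we must know their norms with no loss of a power of $r$.

\begin{proposition}\label{invert}
Let $\xi\in C_c^\infty(N\backslash G,\psi^{-1})$ be supported in $N\mathcal C$, with $\mathcal C$ compact. There is an entire family of sections $\Psi^\xi_s$, supported in $P\,u(E_v^n)\,\mathcal C$, with the following properties.
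\begin{enumerate}
\item $Z(W,\Psi_s^\xi)=\int_{N\backslash G}W\xi$ for every $W$, when $\Re s$ is large.
\item For $\Re s=1/2$ we have $\|\Psi_s^\xi\|^2\asymp\int_{N\backslash G}|\xi|^2$, uniformly in $v$ and $\tau$.
\item For $c\in\mathcal C$, the map $x\mapsto\Psi_s^\xi(u(x)c)$ is a Schwartz function with values in $\tau$. Its seminorms grow at most polynomially in $s$ on vertical strips, uniformly in $c$. As a function of $s$ it is the Mellin transform of a distribution supported in a fixed compact subset of $(0,\infty)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $y$ be the last row of some $a_y\in GL_n(E_v)$. There is a unique vector $\phi(g,y)\in\tau$ such that
$$
\phi(g,y)(b)=\xi(\hat bg)\,|\det b|^{-s-(n+1)/2}\qquad\text{for all }b\in P_na_y.
$$
Indeed, the Kirillov model of $\tau$ contains $C_c^\infty(N_n\backslash P_n,\psi^{-1})$. This is due to Gelfand and Kazhdan at finite places, and to Jacquet \cite{Jac} over $\C$. The inclusion is continuous by the closed graph theorem. So $\phi(g,\cdot)$, extended by zero, is a smooth compactly supported function on the row vectors $E_v^n$. We define
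$$
\Psi^\xi_s(g)=\int_{E_v^n}\phi(g,y)\,dy.
$$
From the definition, $\phi$ is left $U_P$-invariant in $g$, and
$$\phi(\hat ag,y)=|\det a|^{s+(n+1)/2}\tau(a)\phi(g,ya),\qquad\phi(u(x)g,y)=\psi(-\operatorname{tr}yx)\,\phi(g,y).
$$
The first identity shows that $\Psi_s^\xi$ is a section. The second shows that $x\mapsto\Psi_s^\xi(u(x)g)$ is the Fourier transform of $\phi(g,\cdot)$. This gives (3), since $|\det b|$ is bounded above and below when $\xi(\hat bc)\neq0$. Fourier inversion at $y=(0,\dots,0,1)$ gives
$$
\int_{E_v^n}\Psi_s^\xi(u(x)g)(1)\,\psi(\operatorname{tr}x_n)\,dx=\xi(g).
$$
As $N_H\backslash N\cong E_v^n$, this proves (1).

For (2), let $\Re s=1/2$. We use Plancherel's formula, the invariance of the Kirillov norm, and the decomposition of the measure $|\det b|\,db$ along $b\mapsto y$. They give
$$
\int_{E_v^n}\|\Psi_s^\xi(u(x)g)\|^2dx=\int_{E_v^n}\|\phi(g,y)\|^2dy=c_v\int_{N_n\backslash GL_n}|\xi(\hat bg)|^2|\det b|^{-n-1}db.
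$$
For $v\notin S\cup\{\infty\}$, the constant $c_v$ is the volume of the set of primitive vectors, so $c_v\asymp1$. The modulus character of $MU$ is $|\det b|^{n+1}$, so integration over $MU\backslash G$ gives (2).
\end{proof}

For $p\notin S$, let $\xi_p^\circ$ be the function supported on $NK_p$ which is $1$ on $K_p$.

\begin{lemma}\label{atr}
Let $v=r\notin S$ be split. Let $\tau$ be the twist of an unramified representation by a character of conductor $r$ at both places above $r$. For $\xi=\xi_r^\circ$ and $k\in K_r$, the vector $\Psi^\xi_s(u(x)k)$ is independent of $s$. It vanishes unless $r^nx$ is integral, it has norm at most $1$, and it has principal level $r^n$.
\end{lemma}

\begin{proof}
The representation $\tau$ has conductor $r^n$ and trivial $L$-factor. By \cite{Miy}, the restriction to $P_n$ of its newvector $W^{\rm new}$ is supported on $N_n$ times the integral points. Hence $\phi(k,y)=\tau(a_y)^{-1}W^{\rm new}$ for primitive $y$, where $a_y$ is taken integral with unit determinant. For other $y$ we have $\phi(k,y)=0$. This function depends only on $y$ modulo $r^n$, and the assertions follow.
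\end{proof}

\section{Two Large Sieve Inequalities}\label{sievesec}

For $v\in S\cup\{\infty\}$, fix $\xi_v\in C_c^\infty(N\backslash G(\Q_v),\psi^{-1})$ with $\int W_v\xi_v=1$. At a split prime we take $\xi_v$ supported on matrices of unit determinant, so that one choice works for all $\pi\in\F(q)$.

For an adelic vector $z$, put $\|z\|=\prod_w\max_i|z_i|_w$, where $w$ runs over the places of $E$. A non-zero rational vector has $\|z\|\geq1$.

From now on $t$ runs over the finite-adelic matrices whose local components are as in \eqref{series} and are trivial at $S$. We write $\fm(t)$ for the ideal generated by $\det t$, and $\Nm t$ for its norm. We extend $A_\pi$ and $A_\tau$ multiplicatively. These coefficients, and the number of $t$ of a given norm, are bounded by powers of the divisor function.

\subsection{Short sums}

\begin{proposition}\label{short}
There is an $\eta=\eta(n)\in(0,1/10)$ such that, for all complex numbers $b(t)$,
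$$
\sum_{\pi\in\F(q)}|c(\pi)|^2\Big|\sum_{\Nm t\leq2q^\eta}b(t)A_\pi(t)\Big|^2\ll q^m\sum_t|b(t)|^2.
$$
\end{proposition}

\begin{proof}
We define a function $\xi$ on $G(\A)$ which transforms by $\psi^{-1}$ under $N(\A)$. Its component at $v\in S\cup\{\infty\}$ is $\xi_v$. Its component at $q$ is supported on $NK_1$ and equals $q^m-1$ on $K_1$. At the remaining places it is spherical and supported on the double cosets of the $\hat t$. Its value at $\hat t$ is $b(t)$ times the square root of the Borel modulus character. Then
$$
\int_{N(\Q)\backslash G(\A)}\varphi_\pi\,\xi=c(\pi)\sum_tb(t)A_\pi(t),\qquad\int_{N(\Q)\backslash G(\A)}|\xi|^2\asymp q^m\sum_t|b(t)|^2.
$$
Put $\Theta(g)=\sum_{\gamma\in N(\Q)\backslash G(\Q)}\xi(\gamma g)$. By Bessel's inequality, it suffices to show that only $\gamma=1$ contributes to
$$
\|\Theta\|^2=\int_{N(\Q)\backslash G(\A)}\overline{\xi(g)}\sum_\gamma\xi(\gamma g)\,dg.
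$$

Suppose that $\xi(g)\xi(\gamma g)\neq0$. Then $g=u'\omega'$ and $\gamma g=u\omega$ with $u,u'\in N(\A)$. Here $\omega$ and $\omega'$ are bounded at $S\cup\{\infty\}$, lie in $K_1$ at $q$, and have denominators $O(q^{C\eta})$. By changing the representative $\gamma$, we may take $u$ in a fixed compact set. We have
$$
\gamma e_1-e_1=u(\omega\omega'^{-1}e_1-e_1).
$$
The vector in parentheses is divisible by $\bar\fq$, so $\|\gamma e_1-e_1\|\ll q^{C\eta-1}$. For small $\eta$ this forces $\gamma e_1=e_1$.

Write the double coset of $\gamma$ as $Nt_0wN$, with $t_0$ diagonal and $w$ a signed permutation. Then $w$ fixes the index $1$. Integration over $[N]$ kills this coset unless $\psi(u)=\psi(\gamma u\gamma^{-1})$ on $N\cap\gamma^{-1}N\gamma$. This requires every simple root that $w$ keeps positive to remain simple. Applied successively to the simple roots, it shows that $w$ fixes $2,\dots,n$ too. So $w=1$. The same condition then makes $t_0$ scalar, and $t_0e_1=e_1$ gives $t_0=1$.
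\end{proof}

We fix this $\eta$.

\subsection{Long sums}
For $\chi\in\X(R)$ of conductor $r$, define $d_{\pi,\chi}(k)$ by
\begin{equation}\label{ddef}
D_{\pi,\chi}(s)=\sum_{k\geq1}\frac{d_{\pi,\chi}(k)}{k^s}=\frac{L^{S,r}(s,\Pi\times\tau\chi)}{L^{S,r}(2s,\tau,\As^+)}.
\end{equation}
The superscript means that the factors at $S$, $r$ and $\infty$ are omitted. Since $\chi$ is trivial on $\A^\times$, the Asai $L$-functions of $\tau\chi$ and $\tau$ agree. By temperedness, $d_{\pi,\chi}(k)\ll k^\varepsilon$.

The next theorem is the main analytic result of the paper.

\begin{theorem}\label{long}
There is a $\delta_0>0$ with the following property. Let $r\leq2q^{\delta_0}$ be a split prime outside $S$, and let $q^\eta\leq X\leq q^{2n-\eta}$. Let $v$ range over a bounded subset of the space of smooth functions supported in $[1,4]$. Then for all complex numbers $b_\chi$, indexed by the ring class characters of conductor $r$,
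$$
\sum_{\pi\in\F(q)}|c(\pi)|^2\Big|\sum_\chi b_\chi\sum_k\frac{d_{\pi,\chi}(k)}{\sqrt k}\,v\Big(\frac kX\Big)\Big|^2\ll q^m\sum_\chi|b_\chi|^2.
$$
\end{theorem}

\begin{proof}
We may assume that $\sum|b_\chi|^2=1$. Let $\varphi'_\pi$ be the translate of $\varphi_\pi$ by $\kappa\in G(\Q_q)$.

\emph{Step 1: the sum is a period.} For each $\chi$ we choose local sections for $\tau\chi$. At $S\cup\{\infty\}$ we apply Proposition \ref{invert} to the fixed functions $\xi$ chosen above, and at $r$ we apply it to $\xi_r^\circ$. At $q$ we take $\Psi_s^{K_1'}$, and elsewhere $\Psi_s^{K_p}$. At $S\cup\{\infty\}$ the character $\chi$ is unramified, so the estimates of Proposition \ref{invert} are uniform in $\chi$ there.

The product of the local sections at $g\in G(\A)$ is the Whittaker function of a cusp form in $\tau\chi$. Let $\Psi_{\chi,s}(g)$ be the value of this cusp form at the identity. Then $\Psi_{\chi,s}$ is a function on $U_P(\A)M(\Q)\backslash G(\A)$.

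For $\Re s$ large, the integral over $[H]$ of a cusp form on $G$ against a Siegel Eisenstein series unfolds to the integral over $N_H(\A)\backslash H(\A)$ of the product of the two Whittaker functions \cite{GPS,BAS,GRS}. We apply this to every right translate, and integrate over $H(\A)\backslash G(\A)$. The results of Section \ref{localsec} give
$$
\int_{P(\Q)\backslash G(\A)}\varphi'_\pi\,\Psi_{\chi,s}=c(\pi)\,z_\pi z'_{\tau\chi}\,q^{n(s-1/2)}D_{\pi,\chi}(s),
$$
up to a fixed measure constant. Let $\tilde v$ be the Mellin transform of $v$, and put
$$
\Psi=\sum_\chi\frac{b_\chi}{z'_{\tau\chi}}\cdot\frac1{2\pi i}\int\tilde v(s-\tfrac12)\Big(\frac X{q^n}\Big)^{s-1/2}\Psi_{\chi,s}\,ds,\qquad\Theta(g)=\sum_{\gamma\in P(\Q)\backslash H(\Q)}\Psi(\gamma g).
$$
The integral may be taken over any vertical line. By Mellin inversion, we have to show that
\begin{equation}\label{goal}
\sum_\pi\Big|\int_{H(\Q)\backslash G(\A)}\varphi_\pi'\,\Theta\Big|^2\ll q^m.
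\end{equation}

\emph{Step 2: the norm of $\Theta$.} For fixed $g$, the function $h\mapsto\Theta(hg)$ is a sum of incomplete Eisenstein series on $H$, with cuspidal data $\tau\chi$. The global intertwining operator for $\tau\chi|\det|^{s-1/2}$ is a product of finitely many local operators and of the ratio $L(2s-1,\tau,\As^+)/L(2s,\tau,\As^+)$ of partial $L$-functions. By temperedness and Proposition \ref{asai}, it has no pole in $\Re s>1/2$.

We can therefore move the contour in the inner product formula \cite[II.2.1, IV.3]{MW} to $\Re s=1/2$, where the operator is unitary. The formula has two terms, so the square norm of the incomplete Eisenstein series is at most twice that of the function being summed. This inequality extends from $K$-finite to smooth data by approximation. Integrating it over $H(\A)\backslash G(\A)$, we find
$$
\int_{H(\Q)\backslash G(\A)}|\Theta|^2\leq2\int_{U_P(\A)M(\Q)\backslash G(\A)}|\Psi|^2.
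$$

In $\Psi$, the terms for $\chi$ and $\chi'$ are orthogonal unless $\tau\chi\cong\tau\chi'$. This relation makes $\chi/\chi'$ unramified, so it holds for $O(1)$ characters $\chi'$ for each $\chi$. By Rankin-Selberg theory, the Petersson norm on $\tau\chi$ is a constant times the product of the Kirillov norms at $S\cup\{\infty,r,q\}$. The square of this constant is a fixed multiple of the residue of the partial $L$-function of $\tau\times\tau^\vee$, so it is $\asymp1$. On $\Re s=1/2$, the local sections have square norm $O(1)$ at $S\cup\{\infty,r\}$ by Proposition \ref{invert}(2), and $O(q^m)$ at $q$ by \eqref{basic}. Plancherel's formula in $s$ now gives
\begin{equation}\label{norm}
\int_{H(\Q)\backslash G(\A)}|\Theta|^2\ll q^m.
\end{equation}

\emph{Step 3: a region which embeds in $[G]$.} Put $\theta=\eta/4n$. Let $\Omega$ be the set of $\omega\in G(\A)$ such that
$$
\omega_q\in K_1',\qquad\prod_w\max\big(1,\max_{i,j}|\omega_{ij}|_w\big)\leq q^\theta.
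$$
The inverse of $\omega$ satisfies the same bound, because its entries are conjugates of those of $\omega$. Let $\mathcal H$ be the set of $h\in H(\A)$ such that $\|h^{-1}z\|\geq q^{3\theta-1}$ for every non-zero rational vector $z\perp e_0$. Put $\mathcal U=\mathcal H\Omega$.

We claim that $H(\Q)\backslash\mathcal U\to G(\Q)\backslash G(\A)$ is injective. Suppose that $\gamma h\omega=h'\omega'$, and put $y=\omega'\omega^{-1}e_0-e_0$. Then $y$ is divisible by $\bar\fq$, so $\|y\|\ll q^{2\theta-1}$. The vector $z=\gamma e_0-e_0$ is rational and equals $h'y$. Its $e_0$-coordinate is that of $y$, and so it vanishes by the product formula. Thus $z\perp e_0$ and $\|h'^{-1}z\|\ll q^{2\theta-1}$. Since $h'\in\mathcal H$, we get $z=0$, that is, $\gamma\in H(\Q)$.

The forms $\varphi_\pi'$ are orthonormal on $[G]$. So Bessel's inequality and \eqref{norm} give \eqref{goal} with the integral restricted to $H(\Q)\backslash\mathcal U$.

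\emph{Step 4: the complement.} What remains of each integral in \eqref{goal} is at most
\begin{equation}\label{tail}
\sup|\varphi_\pi|\int_{P(\Q)\backslash(G(\A)-\mathcal U)}|\Psi|.
\end{equation}
Every point in the support of $\Psi$ has the form $g=u\,\hat a\,u(x)\,c$, with $u\in U_P(\A)$. Here $c$ lies in a fixed compact set and $c_q\in K_1'$. The vector $x$ is zero outside $S\cup\{\infty,r\}$, is bounded at $S$, and has denominator at most $r^n$ at $r$. By Proposition \ref{invert}(3), Lemma \ref{atr} and the support of $v$, we have $|\det a|\asymp q^n/X$. The range of $X$ then gives
\begin{equation}\label{detsize}
|\det a|^{\pm1/n}\gg q^{4\theta-1}.
\end{equation}

As a height on $[GL_n]$ modulo the center we may take
$$
\hgt(a)=\sup_{0\neq z\in E^n}\max\Big(\frac{|\det a|^{-1/n}}{\|a^{-1}z\|},\ \frac{|\det a|^{1/n}}{\|{}^t\bar az\|}\Big).
$$
Put $h=u\hat a$, and let $z\perp e_0$ be a non-zero rational vector. If $z$ lies in the span of $e_1,\dots,e_n$, then $h^{-1}z=a^{-1}z$. Otherwise the last $n$ coordinates of $h^{-1}z$ are, up to their order, those of ${}^t\bar az'$ for a non-zero rational $z'$. In both cases \eqref{detsize} gives $\|h^{-1}z\|\gg q^{4\theta-1}/\hgt(a)$. So, for $\delta_0$ small, $g$ lies in $\mathcal U$ whenever $\hgt(a)$ and the Euclidean length $|x_\infty|$ are both at most $q^{\theta/10}$.

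On the other hand, take the contour $\Re s=1/2$ in the definition of $\Psi$. Then \eqref{decay}, Proposition \ref{invert}(3) and Lemma \ref{atr} give
$$
|\Psi(g)|\ll_Bq^Cr^{C_B'}\,\hgt(a)^{-B}(1+|x_\infty|)^{-B}
$$
for every $B$, where $C$ does not depend on $B$. Hence \eqref{tail} is $O_B(q^Cr^{C_B'}q^{-\theta B/20})$ for large $B$. We choose first $B$ and then $\delta_0$ so that this is $O(1)$. Since $|\F(q)|\ll q^m$, this completes the proof of \eqref{goal}.
\end{proof}

\section{Galois Conjugates of Central Values}\label{galoissec}

The group $\operatorname{Aut}(\C)$ acts on regular algebraic cuspidal representations, and each of them is fixed by $\operatorname{Aut}(\C/k)$ for some number field $k$ \cite{Clo}. We use the following consequence of Raghuram's theorem on ratios of critical values.

\begin{theorem}[\cite{Rag}]\label{galois}
Let $\Sigma$ and $\Sigma'$ be regular algebraic cuspidal representations of general linear groups over $E$. Suppose that $s_0$ and $s_0+1$ are critical for $L(s,\Sigma\times\Sigma')$, and that $L(s_0+1,\Sigma\times\Sigma')\neq0$. Then for every $\alpha\in\operatorname{Aut}(\C/E)$,
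$$
L(s_0,\Sigma\times\Sigma')=0\quad\Longrightarrow\quad L(s_0,\Sigma^\alpha\times\Sigma'^\alpha)=0.
$$
\end{theorem}

We apply this to $\Sigma=\Pi$ and $\Sigma'=\tau\chi|\det|^{n/2}$. The archimedean factor of $L(s,\Pi\times\tau\chi)$ is $\prod\Gamma_\C(s+|k_i+l_j|)$. By the hypothesis of Theorem \ref{main}, both $1/2$ and $3/2$ are therefore critical. The value at $3/2$ is non-zero by absolute convergence.

Fix a number field $k\supset E$ such that $\G=\operatorname{Aut}(\C/k)$ fixes $\tau|\det|^{n/2}$ and preserves the local conditions on $\Pi$ at $S$. It can be chosen independently of $q$. By \cite{Mok}, each $\Pi^\alpha$ with $\alpha\in\G$ is again the base change of a member of $\F(q)$. So the stabilizer $\G^\pi\subset\G$ of $\Pi$ has index $O(q^m)$. By Theorem \ref{galois},
\begin{equation}\label{invariance}
L(\tfrac12,\Pi\times\tau\chi)=0\quad\Longrightarrow\quad L(\tfrac12,\Pi\times\tau\chi^\alpha)=0\quad\text{for all }\alpha\in\G^\pi.
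\end{equation}

The large sieve inequalities require coefficients which do not depend on $\pi$. We therefore replace $\G^\pi$ by a single subgroup.

Let $\mathcal R$ be the set of split primes in $(R,2R]$, so that $|\mathcal R|\asymp R/\log R$. Let $\operatorname{Cl}_r$ be the ring class group of conductor $r\in\mathcal R$. It has order $\asymp R$, it has a cyclic subgroup of index $h_E$, and it is killed by $D_r=h_E(r-1)$. Here $h_E$ is the class number of $E$. For $D\geq1$, let $\G_D\subset\G$ be the subgroup fixing the $D$-th roots of unity.

\begin{lemma}\label{pin}
There is an integer $D\geq1$ with the following properties.
\begin{enumerate}
\item For all but a proportion $O((\log q)^{-A})$ of the pairs $(\pi,r)\in\F(q)\times\mathcal R$, the groups $\G_D$ and $\G_D\cap\G^\pi$ have the same image in $(\Z/D_r)^\times$.
\item For all but a proportion $O((\log q)^{-A})$ of the $r\in\mathcal R$, the image $\mathfrak h_r$ of $\G_D$ in $(\Z/D_r)^\times$ has index $O(R^{1/6})$.
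\end{enumerate}
\end{lemma}

\begin{proof}
Put $i(\pi,D)=[\G_D:\G_D\cap\G^\pi]$. Since $\G_{DD_r}$ is normal in $\G_D$,
$$
i(\pi,D)/i(\pi,DD_r)=[\G_D:\G_{DD_r}(\G_D\cap\G^\pi)].
$$
This is an integer. If it is $1$, then the two images in (1) coincide.

Let $J=\lceil(\log q)^{A+1}\rceil$, and choose $r_1,\dots,r_J\in\mathcal R$ independently and uniformly. For each $\pi$, the sequence $i(\pi,D_{r_1}\cdots D_{r_j})$ starts at $O(q^m)$. It is at least halved whenever it changes, so it changes $O(\log q)$ times. Averaging over $\pi$ and the $r_i$, we find a $j<J$ for which the probability of a change at step $j+1$ is $O(\log q/J)$. Fix $r_1,\dots,r_j$ for which the conditional probability is equally small, and put $D=D_{r_1}\cdots D_{r_j}$. This proves (1).

The index of $\mathfrak h_r$ is at most $[k:\Q]\gcd(D,D_r)$. The integer $D$ has $O((\log q)^{A+2})$ prime factors. Put $\beta=1/(2A+4)$. The number of $r$ with $\gcd(D,D_r)>R^{1/6}$ is
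$$
\ll\sum_{e\mid D,\ e>R^{1/6}}\frac Re\leq R^{1-\beta/6}\prod_{p\mid D}(1-p^{\beta-1})^{-1}\leq R^{1-\beta/6}\exp\big(O(\sqrt{\log q})\big).
$$
This proves (2).
\end{proof}

Let $\mathcal R'$ be the set of $r$ satisfying the bound in (2). For a character $\chi$ of $\operatorname{Cl}_r$ and an ideal $\fm$ prime to $r$, put
$$
Y_\chi=\{\chi^a:a\in\mathfrak h_r\},\qquad c_\chi(\fm)=\frac1{|Y_\chi|}\sum_{\chi'\in Y_\chi}\chi'(\fm).
$$
If $\fm$ is not prime to $r$, put $c_\chi(\fm)=0$. Let $\mathbb E_\chi$ denote the average over the $\chi\in\X(R)$ with conductor in $\mathcal R'$.

\begin{lemma}\label{orbits}
We have $\mathbb E_\chi|Y_\chi|^{-1}\ll R^{-1/7}$. If $\fm\neq\bar\fm$ has norm at most $q$, then $\mathbb E_\chi|c_\chi(\fm)|^2\ll R^{-1/7}$.
\end{lemma}

\begin{proof}
By positivity we may average over all characters of $\operatorname{Cl}_r$. For $o\mid D_r$, the image of $\mathfrak h_r$ in $(\Z/o)^\times$ has size $\gg oR^{-1/6-\varepsilon}$. There are $O(o)$ characters of order $o$. Summing over the divisors $o$ of $D_r$ gives the first bound.

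Now let $o$ be the order of $\fm$ in $\operatorname{Cl}_r$. By orthogonality, the average of $|c_\chi(\fm)|^2$ is the probability that two random elements of $\mathfrak h_r$ agree modulo $o$. This is $O(R^{-1/6+\varepsilon})$ if $o>R^{1/3}$.

If $o\leq R^{1/3}$, then $\fm^o$ has a generator $x$ with $r\mid x-\bar x$. Here $x\neq\bar x$, because $\fm\neq\bar\fm$. For given $o$ there are $O(1)$ possible $x$, and each $x-\bar x$ has norm at most $4q^o$. So there are $O(o)$ possible primes $r$. In total only $O(R^{2/3})$ primes $r$ have $o\leq R^{1/3}$, and the second bound follows.
\end{proof}

\section{Non-Vanishing for $U(n)\times U(2n+1)$}\label{finalsec}

\subsection{The main term}
Fix a smooth function $w:[0,\infty)\to[0,1]$ which is $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Call $t$ \emph{real} if $\fm(t)$ is stable under conjugation. Since $\fm(t)$ is prime to $S$, it is then generated by a positive integer $j$, and $\Nm t=j^2$. In particular $\chi(\fm(t))=1$ if $r\nmid j$. The terms which survive averaging over $\chi$ make up
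$$
F_r(\pi)=\sum_{t\text{ real},\ r\nmid\Nm t}\frac{A_\pi(t)A_\tau(t)}{\sqrt{\Nm t}}\,w\Big(\frac{\Nm t}{q^\eta}\Big).
$$

\begin{lemma}\label{mainterm}
For each $r\in\mathcal R$, all but $O(q^m(\log q)^{-A})$ of the $\pi\in\F(q)$ satisfy $|F_r(\pi)|\geq1/\log q$.
\end{lemma}

\begin{proof}
Put $B=4(A+C_0)$ and $z=(\log q)^B$, so that $z<r$. For $p\leq z$ outside $S$, let $F_p$ be the sum of $A_\pi(t)A_\tau(t)/\sqrt{\Nm t}$ over the real $t$ supported at $p$. Then $F_p=1+O(1/p)$.

By Theorem \ref{unram} and \eqref{series}, $F_p$ is the average of
$$
L_p(\tfrac12,\Pi\times\tau\nu)/L_p(1,\tau,\As^+)
$$
over the unramified unitary characters $\nu$ of $E_p^\times/\Q_p^\times$. The inverse roots of each of these two Euler factors have absolute value $1$, and are stable under complex conjugation. So $F_p$ is bounded below by a positive constant. It follows that
$$
F^{(z)}(\pi):=\prod_{p\leq z,\ p\notin S}F_p\gg(\log z)^{-C}.
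$$

Expand this product as a sum over the real $t$ for which $j$ is $z$-smooth. We bound the terms with $j>q^{\eta/2}$ by Rankin's trick, with exponent $1/2B$. They contribute at most $q^{-\eta/4B}\exp(O(\sqrt{\log q}))$. Apart from these terms, $F_r(\pi)-F^{(z)}(\pi)$ is a sum over real $t$ with $j>z$ and $\Nm t\leq2q^\eta$. By Propositions \ref{short} and \ref{weight}, the sum of its squared absolute values over $\F(q)$ is
$$
\ll q^m(\log q)^{C_0}\sum_{j>z}j^{-2+\varepsilon}\ll q^m(\log q)^{C_0}z^{-1/2}.
$$
So it exceeds $z^{-1/8}$ in absolute value for only $O(q^m(\log q)^{-A})$ representations. For the others, $|F_r(\pi)|\gg(\log\log q)^{-C}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Take $\delta_0$ as in Theorem \ref{long}, with $\delta_0\leq1/(10mn)$. We discard the pairs $(\pi,r)$ which are exceptional in Lemma \ref{pin} or in Lemma \ref{mainterm}. Each $r\in\mathcal R$ is the conductor of $\asymp R$ characters. So we have discarded a proportion $O((\log q)^{-A})$ of $\F(q)\times\X(R)$.

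Let $(\pi,\chi)$ be a remaining pair with root number $+1$. All members of $Y_\chi$ have conductor $r$. They have the same signs at the ramified primes, and hence the same root number. By Proposition \ref{afe}, there is a single function $V$ such that
\begin{equation}\label{afeuse}
\tfrac12L^{S,r}(\tfrac12,\Pi\times\tau\chi')=\sum_k\frac{d_{\pi,\chi'}(k)}{\sqrt k}\,V\Big(\frac k{q^nr^{mn}}\Big)\qquad\text{for all }\chi'\in Y_\chi.
\end{equation}
We average this over $Y_\chi$, and split the sum using the weights $w(k/q^\eta)$ and $1-w(k/q^\eta)$.

In the first part we may replace $V$ by the constant $\Lambda_r$ of Proposition \ref{afe}. The error is $O(q^{3\eta/4-1/4+\varepsilon})=O(q^{-1/10})$. By \eqref{series}, the first part then becomes $\Lambda_r(F_r(\pi)+E_1(\pi,\chi))$, where
$$
E_1(\pi,\chi)=\sum_{t\text{ not real}}\frac{A_\pi(t)A_\tau(t)\,c_\chi(\fm(t))}{\sqrt{\Nm t}}\,w\Big(\frac{\Nm t}{q^\eta}\Big).
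$$
Propositions \ref{short} and \ref{weight} and Lemma \ref{orbits} give
\begin{equation}\label{e1}
\mathbb E_\chi\sum_{\pi\in\F(q)}|E_1(\pi,\chi)|^2\ll q^{m+\varepsilon}R^{-1/7}.
\end{equation}

Call the second part $E_2(\pi,\chi)$, and set it equal to $0$ when the root number is $-1$. Decompose it smoothly into dyadic pieces, supported on $X\leq k\leq4X$ with $X=2^iq^\eta$ and $i\geq0$. The pieces with $X>q^{2n-\eta}$ are negligible, because $V$ decays rapidly and $q^nr^{mn}\ll q^{n+1/10}$. To each of the remaining $O(\log q)$ pieces we apply Theorem \ref{long}, with coefficients $|Y_\chi|^{-1}$ on $Y_\chi$. Together with Proposition \ref{weight} and Lemma \ref{orbits}, this gives
\begin{equation}\label{e2}
\mathbb E_\chi\sum_{\pi\in\F(q)}|E_2(\pi,\chi)|^2\ll q^{m+\varepsilon}\,\mathbb E_\chi|Y_\chi|^{-1}\ll q^{m+\varepsilon}R^{-1/7}.
\end{equation}

Now suppose that $L(1/2,\Pi\times\tau\chi)=0$. By Lemma \ref{pin}(1) and \eqref{invariance}, the left side of \eqref{afeuse} vanishes for every $\chi'\in Y_\chi$. Therefore
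$$
\Lambda_r\big(F_r(\pi)+E_1(\pi,\chi)\big)+E_2(\pi,\chi)=O(q^{-1/10}).
$$
Since $|\Lambda_r|\asymp1$ and $|F_r(\pi)|\geq1/\log q$, we must have $|E_1|+|E_2|\gg1/\log q$. By \eqref{e1}, \eqref{e2} and Proposition \ref{size}, this happens for a proportion $O(q^{\varepsilon-\delta/7})$ of the pairs $(\pi,\chi)$. Taking $\varepsilon<\delta/7$ proves the theorem. \qed

\appendix
\section{$L$-function estimates}

We record the two facts about $L$-functions used above.

\begin{proposition}\label{asai}
Every partial $L$-function $L^T(s,\tau,\As^+)$, with $\infty\in T$, is entire, has polynomial growth in vertical strips, and is non-zero for $\Re s>1$ and at $s=1$. There is a constant $C_0$ such that $L(1,\Pi,\As^-)\ll(\log q)^{C_0}$ for $\pi\in\F(q)$.
\end{proposition}

\begin{proof}
For a conjugate self-dual cuspidal representation, exactly one of the two completed Asai $L$-functions has a pole at $s=1$. The other is entire, is non-zero at $s=1$, satisfies the usual functional equation, and is bounded in vertical strips \cite{GeS,GrS}. The entire one is $\As^+$ for $\tau$ and $\As^-$ for $\Pi$. This gives the first assertion.

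Since $\Pi$ is tempered, the coefficients of $L(s,\Pi,\As^-)$ are bounded by those of $\zeta(s)^{m^2}$. Its conductor is $O(q^C)$. By the convexity bound, its value at $1$ is a smoothed sum of length $q^C$, up to $O(1)$. That sum is $O((\log q)^{m^2})$.
\end{proof}

\begin{proposition}\label{afe}
For $(\pi,\chi)\in\F(q)\times\X(R)$, the root number of $\Pi\times\tau\chi$ depends only on the signs $\chi(\mathfrak p)$ at the ramified primes $\mathfrak p$ of $E$. If it is $+1$, then
$$
L^{S,r}(\tfrac12,\Pi\times\tau\chi)=2\sum_k\frac{d_{\pi,\chi}(k)}{\sqrt k}\,V\Big(\frac k{q^nr^{mn}}\Big),
$$
where $V$ depends only on these signs and on $r$. Uniformly in $r$, we have $y^iV^{(i)}(y)\ll_{i,B}(1+y)^{-B}$ and
$$
V(y)=\Lambda_r+O(y^{1/4}),\qquad\Lambda_r=L^{S,r}(1,\tau,\As^+),\qquad|\Lambda_r|\asymp1.
$$
\end{proposition}

\begin{proof}
Compute the local root numbers using a character of $\A_E/E$ which is trivial on $\A$ and unramified outside $S$. By conjugate self-duality, each split prime contributes $1$. So does each inert prime outside $S$. At the remaining places $\Pi$ and $\tau$ are fixed, and $\chi$ is trivial except for its signs at the ramified primes. This proves the first assertion.

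The local $L$-factor is $1$ at $r$. It is also $1$ at the split primes of $S$, where $\pi_p$ is supercuspidal and $n<m$. Hence the product $L_S(s)$ of the factors at $S\cup\{\infty\}$ depends only on the signs. By temperedness it is holomorphic and non-zero for $\Re s>0$. The conductor is $D_0q^{2n}r^{2mn}$, with $D_0$ fixed. The functional equation and \eqref{ddef} give the stated formula, with
$$
V(y)=\frac1{2\pi i}\int_{\Re u=2}D_0^{u/2}\,\frac{L_S(\frac12+u)}{L_S(\frac12)}\,L^{S,r}(1+2u,\tau,\As^+)\,e^{u^2}y^{-u}\,\frac{du}u.
$$
The estimates follow from Proposition \ref{asai}, by moving the contour far to the right or to $\Re u=-1/4$.
\end{proof}

\end{document}
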